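# Inertial modes in a rotating spherical shell are never complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Poincaré operator, which governs small inviscid oscillations of a rotating fluid, in a spherical shell of arbitrary aspect ratio. We prove that its spectrum is purely absolutely continuous on an open dense subset of $[-1,1]$, and that in every azimuthal sector the absolutely continuous spectrum is all of $[-1,1]$. Hence the inertial modes are incomplete and their frequencies are nowhere dense. In a full ball they are known to be complete.

## 1. Introduction

Fix $0<\eta<1$ and let $\Omega=\{x\in\mathbb R^3:\eta<|x|<1\}$. Small motions of an ideal incompressible fluid that fills $\Omega$ and rotates about $e_3$ obey
$$\partial_tu+e_3\times u=-\nabla p,\qquad \operatorname{div}u=0,\qquad u\cdot n|_{\partial\Omega}=0 .$$
Let $\mathcal H$ be the orthogonal complement of $\nabla H^1(\Omega)$ in $L^2(\Omega;\mathbb C^3)$, and let $\Pi$ be the projection onto $\mathcal H$. Put $\mathsf Cu=ie_3\times u$. The equations become $\partial_tu=i\mathcal Pu$, where the *Poincaré operator* $\mathcal P=\Pi\mathsf C|_{\mathcal H}$ is self-adjoint and $\|\mathcal P\|\le1$. Its eigenvectors are the *inertial modes*. Whether they are complete is a classical question [Gr]. The shell is the standard model of a liquid planetary core or a stellar envelope.

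Let $Q_\phi$ be the rotation by $\phi$ about $e_3$. A function has *order $m$* if $p\circ Q_\phi=e^{im\phi}p$, and a vector field has order $m$ if $u\circ Q_\phi=e^{im\phi}Q_\phi u$. Accordingly $\mathcal P=\bigoplus_{m\in\mathbb Z}\mathcal P_m$.

### Previous results

The modes of a ball go back to Bryan [Br]. Completeness holds in the ball (Ivers–Jackson–Winch [IJW]) and in all ellipsoids (Backus–Rieutord [BR], Ivers [Iv], Colin de Verdière–Vidal [CV]). Continuous spectrum is known to occur in some planar domains (Ralston [Ra]) and in some axisymmetric containers with edges (Troitskaya [Tr]).

For the shell, Stewartson and Rickard [SR] pointed out in 1969 that the oscillations appear to be singular. Rieutord, Georgeot and Valdettaro [RGV] gave numerical and heuristic evidence that at typical frequencies the rays converge to attractors and no square-integrable mode exists; see also [RV]. To my knowledge, the existence of continuous spectrum had not been proved for any $\eta$.

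The closest rigorous results are planar. Dyatlov, Wang and Zworski [DWZ] proved absolute continuity near frequencies at which the boundary ray map is assumed to be a Morse–Smale circle diffeomorphism. Under the same assumption and for analytic boundaries, Jézéquel and Wang [JW] continued the resolvent across the spectrum. Both papers treat a class of simply connected domains in which no interior ray grazes the boundary.

### The result

**Theorem.** *For every $\eta\in(0,1)$ there is an open dense set $\mathcal G\subset[-1,1]$ such that:*

1. *The spectrum of $\mathcal P$ in $\mathcal G$ is purely absolutely continuous.*
2. *For polynomial vector fields $f,g$, the function $\langle(\mathcal P-\omega)^{-1}\Pi f,g\rangle$ continues holomorphically across $\mathcal G$ from either half-plane.*
3. *For every $m\in\mathbb Z$, $\sigma_{\rm ac}(\mathcal P_m)=[-1,1]$.*

*In particular, the closed span of the inertial modes has infinite codimension in every sector, and the eigenvalues of $\mathcal P$ are nowhere dense.*

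There is no dynamical hypothesis. Some exceptional set is necessary, since every shell has toroidal modes with frequencies $\pm1/(m+1)$, $m\geq1$ [RGV]. I do not determine the measure of $[-1,1]\setminus\mathcal G$ or the singular spectrum there.

### Method

The key idea comes from [DWZ]. The problem is elliptic at complex frequency, and an escape function for the boundary ray map keeps it Fredholm as the frequency becomes real. As in [JW], we implement this by a complex deformation, in the style of Aguilar–Combes [AC].

Three new ingredients are needed for the shell.

- The ray map is discontinuous, and its derivative tends to $0$ and to $\infty$. We use these singularities to prove that Morse–Smale frequencies are dense (§2).
- We turn the escape function into a polynomial vector field that works at the grazing points and on the axis (§§3–4).
- The planar proof that there are no eigenvalues does not carry over. Instead we show that an eigenfunction would be a mode of both the inner and the outer ball, and we exclude this by gap theorems (§5).

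Throughout, the dot product of complex vectors is bilinear.

## 2. The ray map

Let $\lambda=\sin\alpha$ with $0<\alpha<\pi/2$, and put $a=2\alpha$. In a meridian plane with coordinates $y=(r,z)\in\mathbb R^2$, the closed shell is the annulus $D=\{\eta\le|y|\le1\}$. Rays of frequency $\lambda$ have directions $(\pm\sin\alpha,\pm\cos\alpha)$. Put
$$d=(\sin\alpha,\cos\alpha),\qquad k=(\cos\alpha,-\sin\alpha).$$

Let $\mathbb T=\mathbb R/\pi\mathbb Z$, $b=\arcsin\eta$, $I=[-b,b]$ and $\kappa(\chi)=\arcsin(\eta\sin\chi)$. Then $\kappa$ maps $[-\frac\pi2,\frac\pi2]$ onto $I$. On this interval $0\le\kappa'\le\eta$, and $\kappa'$ vanishes only at the ends. Put
$$c=c(a)=\kappa(a-\tfrac\pi2),\qquad S=\{-b,c,b\},\qquad S^*=\{a+b,\ a-c,\ a-b\}.$$
Define $T=T_a:\mathbb T\setminus S\to\mathbb T\setminus S^*$ by
$$T(x)=x+a\quad(x\notin I),\qquad T(\kappa(\chi))=\kappa(\tilde\chi)+a,\tag{1}$$
where $\tilde\chi\in(-\frac\pi2,\frac\pi2)$ and $\tilde\chi\equiv\chi-a \pmod \pi$.

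This is the return map of the rays to the outer circle, modulo the two mirror symmetries. Indeed, after each reflection apply the symmetry that restores the direction $d$, and label the ray by $k\cdot y=\sin x=\eta\sin\chi$. An outer reflection adds $a$ to $x$, and an inner reflection subtracts $a$ from $\chi$. The proofs use only formula (1).

The map $T$ is a bijection with three increasing smooth branches:
$$(-b,c)\to(a-c,a+b),\qquad(c,b)\to(a-b,a-c),\qquad(b,\pi-b)\to(a+b,a+\pi-b).$$
The reflection $\iota(x)=a-x$ satisfies $\iota T\iota=T^{-1}$.

A *connection* of length $n\ge0$ is a relation $T^nv=w$ with $v\in S^*$ and $w\in S$. A *loop* is a connection from $a\pm b$ to $c$. Applying $\iota$ turns a connection from $a-c$ to $\pm b$ into a loop. A periodic orbit is *hyperbolic* if its multiplier is not $1$. "Period" means minimal period, and "speed" means derivative in $a$.

**Lemma 1.** *Let $v\in S^*$, $w\in S$ and $j\ge0$. Wherever they are defined, $T^jv$ has speed at least $1$ and $T^{-j}w$ has speed at most $0$. There are two exceptions, both at $j=0$: the point $c$ has speed in $(0,\eta]$, and the point $a-c$ has speed at least $1-\eta$. Moreover $a-c\notin I$.*

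*For almost every $a$, the map $T_a$ has no connection and all its periodic orbits are hyperbolic.*

*Proof.* If $x$ has speed $\dot x$, then $Tx$ has speed $1+\dot x$ off $I$, and speed
$$1+\kappa'(\tilde\chi)\big(\dot x/\kappa'(\chi)-1\big)$$
on $I$. So $T$ preserves the condition $\dot x\ge1$, and $\partial_aT\ge1-\eta$. The point $a-c$ increases from $b$ to $\pi-b$ as $a$ runs over $(0,\pi)$. It therefore lies outside $I$, and its image has speed at least $1$. This proves the claim for $T^jv$. Applying $\iota$ gives the claim for $T^{-j}w$.

At a connection, $T^nv-w$ has speed at least $1-\eta$. So connections occur for only countably many $a$. Since $\partial_aT^n>0$, the equation $T^n_ax=x$ defines smooth curves $a=a(x)$. Their critical points are the non-hyperbolic periodic points, and Sard's theorem applies. ∎

**Lemma 2.** *The periodic orbits of $T_a$ have at most four distinct periods.*

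*Proof.* Let $F$ be a union of $N$ periodic orbits with distinct periods. Call the components of $\mathbb T\setminus F$ gaps. A gap that misses $S$ is mapped onto a gap, with endpoints on the same orbits. If all its images miss $S$, its two endpoints have the same period. So every pair of distinct adjacent orbits bounds one of the at most three gaps that meet $S$. The adjacency graph of the orbits is connected, so $N-1\le3$. ∎

**Lemma 3.** *If $T_{a_1}$ has a loop of length $n$, then for some $a$ arbitrarily near $a_1$ the map $T_a$ has a hyperbolic periodic orbit of period $n+1$.*

*Proof.* Suppose the loop starts at $a-b$. For small $t>0$, the point $x=\kappa(a-\frac\pi2+t)$ is fixed by $T^{n+1}$ exactly when
$$T_a^n\big(a+\kappa(t-\tfrac\pi2)\big)-\kappa(a-\tfrac\pi2+t)=0 .$$
The left side is smooth near $(t,a)=(0,a_1)$ and vanishes there. Its $t$-derivative there is $-\kappa'(a_1-\frac\pi2)<0$, and its $a$-derivative is positive by Lemma 1. So there are solutions with $t\downarrow0$ as $a\downarrow a_1$.

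The multiplier is $O(t)$, because $T'(x)=O(t)$ and the other $n$ points of the orbit stay away from $S$. For the same reason the period is $n+1$. For a loop starting at $a+b$, use $t<0$ and replace $\kappa(t-\frac\pi2)$ by $\kappa(t+\frac\pi2)$. ∎

The next lemma is a closing argument in the spirit of Peixoto [Pe].

**Lemma 4.** *Suppose $T=T_{a_0}$ has no connection. Let $n\ge1$, and let $A_0,\dots,A_n$ be open arcs with $A_j\cap S=\emptyset$ and $TA_j=A_{j+1}$ for $j<n$. Suppose one endpoint of $A_0$ is $v\in S^*$ and the opposite endpoint of $A_n$ is $w\in S$. Put $\delta=\min_j|A_j|/(1-\eta)$ and assume $\delta<\min(a_0,\pi-a_0)$. Then $T_a^nv(a)=w(a)$ for some $a$ with $|a-a_0|\le\delta$.*

*Proof.* Since there is no connection, the endpoints of $A_j$ are $T^jv$ and $T^{j-n}w$, and $\overline{A_j}\cap S=\emptyset$ for $j<n$. Suppose $v$ is the left endpoint. Increase $a$, and let $A_j(a)$ be the arc between these two moving points. Continue as long as the arcs are nonempty and their closures miss $S$ for $j<n$.

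By Lemma 1, every length decreases at rate at least $1-\eta$. So the process stops at some $a_1\le a_0+\delta$.

For $j<n$ the arcs $A_j(a)$ are nested, so they do not approach $\pm b$. An arc in $(-b,c)$ does not approach $c$, because $c$ moves to the right. An arc in $(c,b)$ does not approach $c$ either, because its left endpoint has speed at least $1>\eta$. Hence the process can stop only when the arcs shrink to points, and this gives the connection.

If $v$ is the right endpoint, decrease $a$ and exchange left and right. ∎

**Proposition 5.** *For a dense set of $a\in(0,\pi)$, the map $T_a$ has no connection, all its periodic orbits are hyperbolic, and every infinite forward orbit is periodic or converges to an attracting periodic orbit. For these $a$:*

**(H)** *For each $x\in\mathbb T$ there is a sign $\pm$ such that $T^{\pm n}x$ is defined for all $n\geq0$ and $(T^{\pm n})'(x)\to0$.*

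*Proof.* In a given open interval of parameters, choose one that maximizes the number of distinct periods of hyperbolic periodic orbits. This is possible by Lemma 2. Hyperbolic orbits persist, so on a smaller interval $J$ their periods are bounded. By Lemma 3, the loops that occur in $J$ have bounded length.

Choose $a_0\in J$ with no connection and only hyperbolic periodic orbits. Connections of bounded length do not occur near $a_0$. Thus **no parameter near $a_0$ has a loop**. We show that $T=T_{a_0}$ has the required properties.

Call an open arc a *homterval* if all forward iterates of $T$ are defined on it, or all backward iterates are.

*Step 1: for small $\varepsilon$, the arcs $(c,c+\varepsilon)$ and $(c-\varepsilon,c)$ are homtervals.* Suppose one of them, $B$, is not. Take minimal $n,n'\geq0$ such that $T^nB$ contains some $w\in S$ and $T^{-n'}B$ contains some $v\in S^*$. For small $\varepsilon$ we have $n\ge2$ and $n'\ge1$. Apply Lemma 4 with the following arc $A_0$.

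- If $w=c$, use the subarc of $TB$ between its endpoint $a\pm b$ and $T^{1-n}w$.
- If $v\ne a-c$, use the subarc of $T^{-n'}B$ between $v$ and $T^{-n'}c$.
- Otherwise $v=a-c$ and $w=\pm b$. Use the subarc of $T^{-n'}B$ between $v$ and $T^{-n-n'}w$. These points differ because there is no connection.

In each case some $A_j$ lies in $B$ or $TB$, so $\delta\to0$ as $\varepsilon\to0$. In each case we obtain a loop at a nearby parameter, using $\iota$ in the third case. This is a contradiction.

Applying $\iota T$ to the two arcs gives homtervals $(b-\varepsilon',b)$ and $(-b,-b+\varepsilon'')$.

Now let $x_j=T^jx_0$ be an infinite forward orbit. Steps 2 and 3 show that it accumulates on a periodic orbit.

*Step 2: the orbit visits one of these four homtervals infinitely often.* Let $W$ be the maximal homterval of the same type (forward or backward) that contains it. If $x_j,x_{j+q}\in W$, then by maximality $T^q$ or $T^{-q}$ maps $W$ increasingly into itself. In either case some subsequence $(x_{j_0+jq})_{j\ge0}$ lies in $W$ and is monotone.

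Hence for each $i\geq0$ the sequence $x_{j_0+i+jq}$ has a one-sided limit $z_i$, and $z_{i+q}=z_i$. If some $z_i$ were in $S$, then $z_{i+1}\in S^*$ and we would obtain a connection. So the $z_i$ form a periodic orbit.

*Step 3: the orbit eventually avoids the four homtervals.* We use the Denjoy–Schwartz argument [Sc]. The orbit eventually stays in
$$K_0=[-b+\varepsilon'',c-\varepsilon]\cup[c+\varepsilon,b-\varepsilon']\cup[b,\pi-b].$$
Set $T(\pm b)=a\pm b$. Then $T$ is smooth and injective on $K_0$, and $\log T'$ has a Lipschitz constant $L$ there. Choose $r_0>0$ such that every arc shorter than $r_0$ with endpoints in $K_0$ lies in $K_0$.

The limit set of the orbit contains a minimal compact invariant set $K\subset K_0$. Suppose $K$ is infinite. Then it has no periodic or isolated points, and $T|_K$ is a locally increasing homeomorphism of $K$.

Let $z$ be the right endpoint of a gap $G_0$ of $K$. The points $T^nz$ are right endpoints of distinct gaps $G_n$, so $\sum|G_n|\le\pi$. Replacing $z$ by an iterate, assume $|G_n|<r_0/2$ for all $n$. Then $TG_n=G_{n+1}$.

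Choose $H_0=[z,z']$ with $z'\in K$ and $0<|H_0|\le e^{-2\pi L}|G_0|$. By induction, $H_n=T^nH_0$ is an arc with $|H_n|\le|G_n|$. Indeed, the distortion of $T^n$ on $G_0\cup H_0$ is at most $\exp(2L\sum_{j<n}|G_j|)\le e^{2\pi L}$. So $|H_n|\to0$.

Since $z$ is recurrent from the right, $H_n\subset H_0$ for some $n\ge1$. Then $T^{jn}z$ converges monotonically to a periodic point of $K$, a contradiction. So $K$ is a periodic orbit. It avoids $\pm b$ because there is no connection.

*Step 4: conclusion.* The periodic orbit just found is hyperbolic. If it attracts, $(x_j)$ converges to it. If it repels, it has a neighbourhood $U$ whose backward images shrink to it. Since $x_j\in U$ for arbitrarily large $j$, the point $x_0$ is then periodic.

By $\iota$, the analogous statement holds for backward orbits. Since there is no connection, every point has an infinite forward or backward orbit. This gives (H). ∎

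## 3. An escape field

**Lemma 6.** *Assume (H). There are real trigonometric polynomials $F,G$ on $\mathbb T$ with $F\circ\iota=-F$ and $G\circ\iota=-G$ such that*
$$\begin{aligned}
&F(x)<F(x+a)&&(b\le x\le\pi-b),\\
&F(\kappa(\chi))<\kappa'(\chi)G(\chi),\qquad \kappa'(\chi)G(\chi+a)<F(\kappa(\chi)+a)&&(|\chi|\le\tfrac\pi2),\\
&G(\tfrac\pi2)<0<G(\tfrac\pi2+a).
\end{aligned}\tag{2}$$

*Proof.* The conditions (2) are open and convex, and they are invariant under $(F,G)\mapsto(-F\circ\iota,-G\circ\iota)$. So it suffices to find a continuous solution, with no symmetry. We argue by duality, as in [Su].

Suppose there is none. By Hahn–Banach, a nonzero positive measure annihilates the five differences in (2), for all continuous $F,G$. It consists of finite measures $\mu_0$ on $[b,\pi-b]$ and $\mu_1,\mu_2$ on $[-\frac\pi2,\frac\pi2]$, and numbers $m_1,m_2\ge0$. With $\tau(x)=x+a$, the terms in $F$ and in $G$ give
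$$\nu:=\mu_0+\kappa_*\mu_1=\tau_*(\mu_0+\kappa_*\mu_2),\qquad
\kappa'\mu_1+m_2\delta_{\pi/2+a}=\tau_*(\kappa'\mu_2)+m_1\delta_{\pi/2}$$
on $\mathbb T$. The measures $\kappa'\mu_i$ have no mass at $\pi/2$. Comparing masses at $\pi/2$ and $\pi/2+a$ gives $m_1=m_2=0$.

We have $T'=\kappa'(\tilde\chi)/\kappa'(\chi)$ on $I$ and $T'=1$ off $I$. So the two identities give $\nu(TA)=\int_Ad\nu/T'$ for Borel sets $A\subset\mathbb T\setminus S$. Hence
$$\int_A\frac{d\nu}{(T^n)'}=\nu(T^nA)\le\nu(\mathbb T)$$
for every $n\in\mathbb Z$ and every $A$ on which $T^n$ is defined. By (H) and Fatou's lemma, $\nu=0$. Then all the $\mu_i$ vanish, a contradiction. ∎

Let $\sigma(r,z)=(-r,z)$. An *escape field* for $\lambda$ is a real polynomial vector field $V$ on $\mathbb R^2$, tangent to $\partial D$, such that
$$V\circ\sigma=\sigma V,\qquad k\cdot(DV)d>0\quad\text{on }D.$$
Let $\mathcal M$ be the set of $\lambda\in(0,1)$ that have an escape field.

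**Proposition 7.** *The set $\mathcal M$ is open and dense in $(0,1)$.*

*Proof.* Openness is clear. By Proposition 5 it suffices to construct $V$ under (H).

Write $y=R(\sin\theta,\cos\theta)$ and use the orthonormal coordinates
$$s=k\cdot y=R\sin(\theta-\alpha),\qquad t=d\cdot y=R\cos(\theta-\alpha).$$
The functions $F(\theta+\alpha)$ and $G(\theta+\alpha)$ are odd trigonometric polynomials in $\theta$. So there is a $\sigma$-symmetric polynomial field $V_0$ equal to $F(\theta+\alpha)\partial_\theta$ on the outer circle and to $G(\theta+\alpha)\partial_\theta$ on the inner circle.

Put $W_0=k\cdot V_0$. Since $\partial_\theta s=t$, its boundary values are as follows, for $|x|,|\chi|\le\pi/2$.

| Point $(s,t)$ | $W_0$ |
|---|---|
| $(\sin x,-\cos x)$ | $\cos x\,F(x)$ |
| $(\eta\sin\chi,-\eta\cos\chi)$ | $\eta\cos\chi\,G(\chi)$ |
| $(\eta\sin\chi,\eta\cos\chi)$ | $\eta\cos\chi\,G(\chi+a)$ |
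| $(\sin x,\cos x)$ | $\cos x\,F(x+a)$ |

Note that $\eta\cos\chi=\kappa'(\chi)\cos\kappa(\chi)$. So (2) says that $W_0$ is larger at the end than at the start of every chord of $D$ with direction $d$. This includes chords that end at a tangency. At the four tangency points, $\partial_tW_0$ equals $F(\frac\pi2+a)$ or $G(\frac\pi2+a)$. Both are positive, the first because $F(\frac\pi2+a)=-F(\frac\pi2)$.

Thus on each line $s=s_0$ there is a smooth function $W(t)$, with $W'>0$ in $D$, that agrees with $W_0$ at boundary points and to first order at tangencies. Let $\rho=(1-|y|^2)(|y|^2-\eta^2)$. Then $H_{s_0}(t)=(W-W_0)/\rho$ is smooth on the line, and $\partial_t(W_0+\rho H_{s_0})>0$ in $D$ for $s$ near $s_0$.

A partition of unity in $s$, followed by $C^1$ approximation, gives a polynomial $H$ with $\partial_t(W_0+\rho H)>0$ on $D$. Define $Y$ by $k\cdot Y=H$ and $\sigma k\cdot Y=H\circ\sigma$. Then $V=V_0+\rho Y$ is an escape field. ∎

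By symmetry, an escape field has the form $(rV_1(r^2,z),V_2(r^2,z))$. We identify it with the rotation-invariant polynomial field $(x_1V_1,x_2V_1,V_2)$ on $\mathbb R^3$, which is tangent to $\partial\Omega$.

## 4. Complex deformation

For $\omega\ne0,\pm1$, put
$$M_\omega=(\mathsf C-\omega)^{-1}=N_\omega+\frac{\mathsf C}{1-\omega^2},\qquad
N_\omega=\operatorname{diag}\Big(\frac{\omega}{1-\omega^2},\frac{\omega}{1-\omega^2},-\frac1\omega\Big).$$

**Proposition 8.** *Let $\lambda\in\mathcal M$, and let $f,g$ be polynomial vector fields of order $m$.*

*(a) The function $\langle(\mathcal P-\omega)^{-1}\Pi f,g\rangle$ continues meromorphically to a neighbourhood of $\lambda$ from either half-plane.*

*(b) The projection of $\Pi f$ onto $\ker(\mathcal P-\lambda)$ is $-M_\lambda\nabla p$, where $p\in H^1(\Omega)$ has order $m$ and*
$$\int_\Omega M_\lambda\nabla p\cdot\nabla\bar q=0\qquad\text{for all }q\in H^1(\Omega).\tag{3}$$
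*The traces of $p$ on both spheres are real analytic away from the poles.*

*Proof. Step 1: the deformed equation.* Let $X$ be the space of $H^1$ functions of order $m$, modulo constants if $m=0$, with norm $\|\nabla p\|$. In estimates we use representatives of mean zero.

For $\operatorname{Im}\omega\ne0$ we have $(\mathcal P-\omega)^{-1}\Pi f=M_\omega(f-\nabla p_\omega)$, where $p_\omega\in X$ solves
$$\int M_\omega\nabla p_\omega\cdot\nabla\bar q=\int M_\omega f\cdot\nabla\bar q\qquad(q\in X).$$
The left side defines an isomorphism from $X$ to its antidual $X^*$, because $\operatorname{Im}M_\omega=(\operatorname{Im}\omega)M_\omega^*M_\omega$ is definite.

Let $V$ be an escape field, let $\Phi_t$ be the flow of $-V$, and put $J_t=D\Phi_t$. On $\overline\Omega$ these are holomorphic in $t$ for small $|t|$. Define $A(\omega,t):X\to X^*$ and $\ell(\omega,t)\in X^*$ by
$$\begin{aligned}
A(\omega,t)(p,q)&=\int (M_\omega J_t^{-T}\nabla p)\cdot(J_t^{-T}\nabla\bar q)\det J_t,\\
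\ell(\omega,t)(q)&=\int (M_\omega f\circ\Phi_t)\cdot(J_t^{-T}\nabla\bar q)\det J_t .
\end{aligned}$$
Both are holomorphic in $(\omega,t)$. Put $p_{\omega,t}=A(\omega,t)^{-1}\ell(\omega,t)$ where the inverse exists. For real $t$, a change of variables gives $p_{\omega,t}=p_\omega\circ\Phi_t$.

On a sphere $|x|=R$, with $R\in\{\eta,1\}$, put $\zeta=x_3/R$. There $\Phi_t$ fixes the azimuth and acts on $\zeta$ by the flow $\varphi_t$ of a real polynomial field $v(\zeta)\partial_\zeta$.

The field $\mathsf C\nabla p$ is divergence free, and $x\cdot\mathsf C\nabla p=mp$. Integrating this term by parts gives
$$A(\omega,t)(p,q)=\int_\Omega N_{\omega,t}\nabla p\cdot\nabla\bar q+\frac m{1-\omega^2}\int_{\partial\Omega}p\bar q\,\frac{\varphi_t'(\zeta)}{x\cdot n}\,dS,\tag{4}$$
where $N_{\omega,t}=(\det J_t)J_t^{-1}N_\omega J_t^{-T}$. This holds for real $t$, and hence for small complex $t$.

*Step 2: the estimate.* For a real, smooth, rotation-invariant function $h$, put
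$$E=\partial_t(e^{th}N_{\lambda,t})|_{t=0}=(DV)N_\lambda+N_\lambda(DV)^T+(h-\operatorname{div}V)N_\lambda .$$
This real symmetric matrix splits into a meridian block and an azimuthal entry.

In the meridian plane, $N_\lambda k=d/\cos\alpha$. So $k\cdot N_\lambda k=0$ and $k\cdot Ek>0$. By symmetry $\sigma k\cdot E\sigma k>0$. Since $\sigma k\cdot N_\lambda k\ne0$, the condition $\sigma k\cdot Ek=0$ determines $h$, which is a polynomial even in $r$. With this choice the meridian block is positive definite.

On the axis the azimuthal and radial entries of $E$ coincide, so $E$ is positive definite near the axis. Away from the axis, $|r^{-1}\partial_\phi p|=|mp|/r\le C|p|$. Therefore
$$\int E\nabla p\cdot\nabla\bar p\ge c_0\|\nabla p\|^2-C\|p\|^2\qquad(p\in X).$$

Test (4), with $t=i\tau$ and $\tau>0$, against $q=e^{-i\tau h}p$. The boundary term and the term containing $\nabla h$ are $O(\|p\|\|\nabla p\|)$, by the trace and Poincaré inequalities. Also
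$$e^{i\tau h}N_{\omega,i\tau}=N_\omega+i\tau E+O(\tau^2+\tau|\omega-\lambda|),$$
and $\operatorname{Im}N_\omega$ is $\operatorname{Im}\omega$ times a bounded positive matrix. Taking imaginary parts, we find $\epsilon,c_1>0$ such that
$$c_1\tau\|p\|_X\le C\|A(\omega,i\tau)p\|_{X^*}+C\|p\|_{L^2}$$
for $0<\tau<\epsilon$ and
$$\omega\in U_\tau:=\{|\omega-\lambda|<\epsilon,\ \operatorname{Im}\omega>-c_1\tau\}.$$
Since $X$ embeds compactly in $L^2$, the operator $A(\omega,i\tau)$ is semi-Fredholm on $U_\tau$.

*Step 3: continuation.* The operator $A(\omega,t)$ is invertible for $(\omega,t)$ near $(\lambda+i\epsilon/2,0)$. So for all small $\tau>0$, $A(\omega,i\tau)$ has index zero on $U_\tau$. By the analytic Fredholm theorem, $p_{\omega,i\tau}$ is meromorphic there.

Let $\bar g$ be the polynomial field with conjugated coefficients. For real $t$,
$$\langle(\mathcal P-\omega)^{-1}\Pi f,g\rangle=\int M_\omega f\cdot\bar g-\int (M_\omega J_t^{-T}\nabla p_{\omega,t})\cdot(\bar g\circ\Phi_t)\det J_t .$$
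For $\omega$ near $\lambda+i\epsilon/2$ this identity extends to $t=i\tau$. Its right side is then meromorphic in $U_\tau$. Using $t=-i\tau$ treats the lower half-plane. This proves (a).

*Step 4: analytic traces.* As $\omega\to\lambda$ vertically from either side, $(\lambda-\omega)(\mathcal P-\omega)^{-1}\Pi f$ tends to the projection in (b). Hence $(\lambda-\omega)p_\omega$ tends in $X$ to some $p$. The projection equals $-M_\lambda\nabla p$, and (3) says that it lies in $\mathcal H$.

Fix a sphere $|x|=R$ and a point $\zeta_0\in(-1,1)$. By adding a small multiple of $|x|^2e_3-x_3x$ to $V$, we may assume $v(\zeta_0)\ne0$. If $m=0$, fix the additive constants by $\int_{|x|=R}p_{\omega,t}\varphi_t'\,dS=0$.

Put $\xi=(x_1-ix_2)^m$ if $m\ge0$, and $\xi=(x_1+ix_2)^{|m|}$ otherwise. On the sphere, $p\xi$ is a function of $\zeta$ alone. Consider its Cauchy transform
$$\mathcal K(w)=\int_{|x|=R}\frac{p\,\xi}{w-\zeta}\,dS .$$
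Apply the argument of Step 3 to this integral with $p_\omega$ in place of $p$, and take residues at $\lambda$. For large $|w|$ we get
$$\mathcal K(w)=\int_{|x|=R}p_\pm\,\frac{(\xi\circ\Phi_{\pm i\tau})\,\varphi_{\pm i\tau}'(\zeta)}{w-\varphi_{\pm i\tau}(\zeta)}\,dS,
\qquad p_\pm=-\operatorname{Res}_{\omega=\lambda}p_{\omega,\pm i\tau}.$$
The right side is holomorphic off the curve $\Gamma_\pm=\varphi_{\pm i\tau}([-1,1])$.

We have $\varphi_{\pm i\tau}(\zeta)=\zeta\pm i\tau v(\zeta)+O(\tau^2)$. So for small $\tau$, in a thin vertical strip around $\zeta_0$, the two curves lie strictly on opposite sides of the real axis. Hence $\mathcal K$ continues across $\zeta_0$ from above and from below. Its jump is a constant multiple of $p\xi$, which is therefore analytic near $\zeta_0$. ∎

## 5. Absence of eigenvalues

The set
$$Z=\{\eta\}\cup\Big\{\frac m{l(l+1)}:1\le m\le l\Big\}\cup\Big\{\frac{8m}{4m^2+3}:m\ge1\Big\}$$
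accumulates only at $0$.

**Proposition 9.** *Let $\lambda\in(0,1)\setminus Z$. Suppose $p\in H^1(\Omega)$ has order $m$, satisfies (3), and has real analytic traces away from the poles. Then $p$ is constant.*

We use **Fabry's gap theorem** [Fa]: if $n_j/j\to\infty$ and $\sum c_jt^{n_j}$ has finite positive radius of convergence, then it continues across no point of its circle of convergence.

Write $\lambda=\cos\vartheta$ and put
$$\mathbf e=(\sin\vartheta,0,\cos\vartheta),\qquad 
\mathbf w=M_\lambda\mathbf e=\frac{(\cos\vartheta,\ i,\ -\sin\vartheta)}{\sin\vartheta}.$$
Then $\mathbf w\cdot\mathbf e=0$, so $\mathbf w$ is a complex tangent vector to the unit sphere at $\mathbf e$.

Let $Y_l$, $l\ge|m|$, be the normalized spherical harmonics of order $m$. Let $P_l$ and $P_l^{|m|}$ be the Legendre polynomials and associated Legendre functions. Define
$$\Lambda=\{l\geq|m|:\ \bar{\mathbf w}\cdot\nabla Y_l(\mathbf e)=0\}
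=\{l\geq |m|:\ (1-\lambda^2)(P_l^{|m|})'(\lambda)=mP_l^{|m|}(\lambda)\}.$$
The second condition is Bryan's dispersion relation for the ball.

**Lemma 10.** *Let $\lambda\in(0,1)\setminus Z$.*

*(i) If $l\in\Lambda$ and $l\ne0$, then $l-2\ge|m|$ and $l-2\notin\Lambda$.*

*(ii) The number of elements of $\Lambda$ in $[N,2N]$ is bounded independently of $N$.*

*(iii) $|Y_l(\mathbf e)|$ is bounded away from zero for $l\in\Lambda$.*

*Proof.* Put $l_0=\max(|m|,1)$, $\mu=|m-1|$ and $\nu=|m+1|$. For $l\ge l_0$, we have $l\in\Lambda$ exactly when the Jacobi polynomial $P^{(\mu,\nu)}_{l-l_0}$ vanishes at $\lambda$. For $m\ge1$ this follows from $P_l^m\propto(1-x^2)^{m/2}P^{(m,m)}_{l-m}$ and
$$\tfrac{d}{dx}\big[(1-x)^mP_n^{(m,m)}\big]=-(n+m)(1-x)^{m-1}P_n^{(m-1,m+1)}.$$
For $m\le-1$ reflect $x$, and for $m=0$ use $P_l'\propto P_{l-1}^{(1,1)}$.

(i) The monic multiples $\pi_l$ of $P^{(\mu,\nu)}_{l-l_0}$ satisfy the Jacobi recurrence
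$$\pi_{l+1}=\Big(x-\frac m{l(l+1)}\Big)\pi_l-\beta_l\pi_{l-1},\qquad \pi_{l_0}=1,\quad\pi_{l_0-1}=0,\quad\beta_l>0 .$$
No two consecutive terms vanish at $\lambda$. So $\pi_l(\lambda)=\pi_{l-2}(\lambda)=0$ with $l>l_0$ would force $\lambda=m/(l(l-1))$, which is excluded. This also rules out $l=l_0+1$.

(ii) Put $L=l+\frac12$. The classical expansion [DLMF, §18.15(i)] shows that, for fixed $\vartheta$, the value $P^{(\mu,\nu)}_{l-l_0}(\cos\vartheta)$ is a positive multiple of
$$\operatorname{Re}\Big[e^{i(L\vartheta-\mu\pi/2-\pi/4)}\Big(1+\frac{k_1}L+\frac{k_2}{L^2}+\frac{k_3}{L^3}\Big)\Big]+O(L^{-4}).\tag{5}$$
Here the $k_i$ are complex constants, and
$$\gamma:=\operatorname{Im}k_1=\tfrac14\Big[(\tfrac14-\nu^2)\tan\tfrac\vartheta2-(\tfrac14-\mu^2)\cot\tfrac\vartheta2\Big]=\frac{(4m^2+3)\lambda-8m}{8\sin\vartheta}\ne0 .$$
So for large $l\in\Lambda$ there are integers $j_l$ with
$$\pi j_l=L\vartheta+\gamma_0+\gamma L^{-1}+\gamma_2L^{-2}+\gamma_3L^{-3}+O(L^{-4}),$$
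where the $\gamma_i$ are real constants.

We now use Jarník's lattice point argument [Ja]. Take large $l_1<l_2<l_3\le2l_1$ in $\Lambda$. The second divided difference of $\pi j_l$ at these points is $\gamma/(L_1L_2L_3)+O(l_1^{-4})$. It is therefore nonzero and $O(l_1^{-3})$. It is also $\pi$ times an integer divided by $(l_2-l_1)(l_3-l_1)(l_3-l_2)$. Hence $l_3-l_1\ge c_2l_1$ for a constant $c_2>0$, which gives (ii).

(iii) For $l\in\Lambda$ we have $Y_l(\mathbf e)\ne0$, since $P_l^{|m|}$ has no double zero in $(-1,1)$. Laplace's formula gives
$$|Y_l(\mathbf e)|=\frac{|\cos(L\vartheta-|m|\pi/2-\pi/4)|}{\pi\sqrt{\sin\vartheta}}+O(L^{-1}).$$
Since $\mu=|m|\pm1$, (5) shows that the numerator tends to $1$ along $\Lambda$. ∎

*Proof of Proposition 9. Step 1: both traces contain only degrees in $\Lambda$.* For a real smooth $q$ depending only on $\mathbf e\cdot x$, the field $M_\lambda\nabla q=q'\mathbf w$ is divergence free. Since $M_\lambda$ is Hermitian, (3) gives
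$$\int_{\partial\Omega}p\,q'(\mathbf e\cdot x)\,\bar{\mathbf w}\cdot n\,dS=0 .$$
Let $g_R(s)\,ds$ be the image of the measure $p\,(\bar{\mathbf w}\cdot x/R)\,dS$ on $|x|=R$ under $s=\mathbf e\cdot x$. The identity above says that $g_1=g_\eta$.

The function $g_R(s)$ is an integral over the circle $\{|x|=R,\ \mathbf e\cdot x=s\}$. It vanishes for $|s|>R$. It is analytic for $|s|<R$ unless the circle contains a pole, that is, unless $s=\pm\lambda R$.

Since $\lambda\ne\eta$, at every point of $(-1,1)$ at least one of $g_1,g_\eta$ is analytic. Their common value is therefore analytic on $(-1,1)$, and it vanishes for $|s|>\eta$. So $g_1=g_\eta=0$.

Write $p(R\hat x)=\sum_la_{R,l}Y_l(\hat x)$ for $|\hat x|=1$. For every unit vector $e$,
$$\int_{S^2} p(R\hat x)P_l(e\cdot\hat x)\,d\hat x=\frac{4\pi}{2l+1}a_{R,l}Y_l(e).$$
Differentiate at $e=\mathbf e$ in the direction $\bar{\mathbf w}$. The left side gives zero because $g_R=0$. Hence $a_{R,l}=0$ for $l\notin\Lambda$.

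*Step 2: the coefficients decay exponentially.* Let $\xi$ and $\zeta$ be as in §4. By the Gegenbauer generating function, for $|t|<1$,
$$\int_{-1}^1\frac{(p\xi)(\zeta)\,d\zeta}{(1-2\zeta t+t^2)^{|m|+1/2}}=\sum_{l\in\Lambda}\varkappa_la_{R,l}t^{l-|m|},\qquad|\varkappa_l|^{1/l}\to1 .$$
Since $p\xi$ is analytic near $\zeta=0$, we can deform the contour there and continue the left side across $t=i$. By Lemma 10(ii) and Fabry's theorem, the radius of convergence exceeds $1$.

*Step 3: $p$ is a mode of both balls.* By Step 2 and Lemma 10(iii), the series
$$f_R(s)=\sum_{l\in\Lambda}c_{R,l}P_l(s/R),\qquad c_{R,l}=\frac{(2l+1)a_{R,l}}{4\pi\overline{Y_l(\mathbf e)}},$$
is holomorphic near $[-R,R]$. Introduce Whittaker's integral
$$\mathcal Wf(x)=\frac1{2\pi}\int_0^{2\pi}f(Q_\phi\mathbf e\cdot x)\,e^{im\phi}\,d\phi .$$
The field $M_\lambda\nabla\mathcal Wf$ is divergence free. The addition theorem and its derivative along $\mathbf w$ give, on the unit sphere,
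$$\mathcal WP_l=\frac{4\pi}{2l+1}\overline{Y_l(\mathbf e)}\,Y_l,\qquad 
x\cdot M_\lambda\nabla\mathcal WP_l=\frac{4\pi}{2l+1}\overline{\bar{\mathbf w}\cdot\nabla Y_l(\mathbf e)}\,Y_l .$$
So $p_R=\mathcal Wf_R$ is smooth on the closed ball $B_R$ and equals $p$ on its boundary. It also satisfies (3) with $B_R$ in place of $\Omega$.

Let $\tilde p$ equal $p-p_1$ on $\Omega$, $p_\eta-p_1$ on $B_\eta$, and $0$ outside $B_1$. Then $\tilde p\in H^1(\mathbb R^3)$. Combining the three weak equations gives $\operatorname{div}N_\lambda\nabla\tilde p=0$ on $\mathbb R^3$. The Fourier transform of $\tilde p$ is thus an $L^2$ function supported on a cone of measure zero, so $\tilde p=0$.

Hence $p=\mathcal Wf_1$ on $\Omega$, and $\mathcal W(f_1-f_\eta)=0$ near the origin. The polynomial $\mathcal W(s^n)$ is homogeneous of degree $n$. For $n\ge|m|$ it is positive at $(1,0,1)$. Therefore
$$f_1-f_\eta\ \text{ is a polynomial of degree less than }|m|.\tag{6}$$

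*Step 4: $f_1$ is entire.* The Legendre series for $f_R$ has a domain of convergence $\mathcal E_R$, which is the interior of an ellipse with foci $\pm R$, or else $\mathbb C$. We claim that $f_R$ continues across no boundary point of $\mathcal E_R$; compare Nehari [Ne].

Rescale so that $R=1$. Write $f=\sum c_lP_l$ and $1/\varrho=\limsup|c_l|^{1/l}$, and put $w=\frac12(t+t^{-1})$. The boundary ellipse is the image of $|t|=\varrho$. For $1<|t|<\varrho$,
$$\sum_l\frac{2c_l}{2l+1}t^l=\sum_\pm(1\mp t^{-1})\int_0^1f\big(w+(\pm1-w)y^2\big)\,dy .\tag{7}$$
It suffices to check (7) for $f=P_l$, when both sides are Laurent polynomials in $t$. For $0<t<1$, both sides then equal $\int_{-1}^1P_l(\zeta)(1-2\zeta t+t^2)^{-1/2}d\zeta$; for the right side, write $\int_{-1}^1=\int_{-1}^w-\int_1^w$.

By (7) and convexity, a continuation of $f$ across a point of the ellipse would continue the power series across a point of $|t|=\varrho$. Fabry's theorem forbids this, which proves the claim.

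By (6), neither of $\mathcal E_1,\mathcal E_\eta$ contains a boundary point of the other. Both are convex and contain $0$, so they coincide. Ellipses with different foci are different, so both sets are $\mathbb C$.

*Step 5: $f_1$ is constant.* Write $c_l=c_{1,l}$ and $P_l(\eta y)=\sum_nB_{l,n}P_n(y)$. Then $|B_{l,n}|\le2n+1$, and $B_{l,n}=0$ unless $l-n\in\{0,2,4,\dots\}$. Comparing the two leading coefficients gives
$$B_{l,l-2}=-\tfrac12(2l-3)(1-\eta^2)\eta^{l-2}.$$

Let $l\in\Lambda\setminus\{0\}$. By (6) and Lemma 10(i), the coefficient of $P_{l-2}(y)$ in $f_1(\eta y)$ vanishes, and so does $c_{l-2}$. Hence
$$|c_l|\le\frac{2}{(1-\eta^2)\eta^{l-2}}\sum_{l'>l}|c_{l'}| .$$

List $\Lambda\setminus\{0\}$ as $l_1<l_2<\cdots$ and put $s_j=\sum_{i\ge j}|c_{l_i}|$. For some constant $K>1$ we have $s_j\le K^{l_j}s_{j+1}$. If $\Lambda$ is finite, this gives $s_1=0$ at once. Otherwise Lemma 10(ii) gives $l_1+\dots+l_j\le Cl_j$, and so
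$$s_1\le K^{Cl_j}s_{j+1}.$$
Since $f_1$ is entire, $s_{j+1}$ decays faster than every exponential in $l_j$. So again $s_1=0$. Thus $f_1$ is constant, and so is $p=\mathcal Wf_1$. ∎

## 6. Proof of the theorem

Put $\mathcal G=\{\pm\lambda:\lambda\in\mathcal M\setminus Z\}$. This set is open and dense in $[-1,1]$, and it does not depend on $m$. Complex conjugation carries $\mathcal P_m$ to $-\mathcal P_{-m}$, so it suffices to treat $\lambda\in\mathcal M\setminus Z$.

**Parts 1 and 2.** Every polynomial field is a finite sum of polynomial fields of pure order, and their images under $\Pi$ span a dense subspace of $\mathcal H$. By Propositions 8(b) and 9, each of these images is orthogonal to $\ker(\mathcal P-\lambda)$. So $\lambda$ is not an eigenvalue.

It follows that $(\lambda-\omega)(\mathcal P-\omega)^{-1}\to0$ strongly as $\omega\to\lambda$ vertically. The continuations in Proposition 8(a) therefore have no pole at $\lambda$. This proves part 2. By Stone's formula, the spectral measure of $\Pi f$ has an analytic density on $\mathcal G$ for every polynomial $f$. Part 1 follows by density.

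**Part 3.** Let $\lambda\in(0,1)$, and let $\chi\not\equiv0$ be smooth and supported in the interior of $D\cap\{r>0\}$. Put
$$U_n=M_\lambda\nabla\big(\chi(y)e^{im\phi}e^{ink\cdot y}\big).$$
Then $\|U_n\|\to\infty$ and $\Pi(\mathsf C-\lambda)U_n=0$.

Since $k\cdot N_\lambda k=0$, we have $\operatorname{div}U_n=(n\chi_1+\chi_2)e^{ink\cdot y}$ with fixed smooth $\chi_1,\chi_2$ supported away from the axis and the boundary. One integration by parts shows that this is bounded in the dual of $H^1(\Omega)$. So $(1-\Pi)U_n$ is bounded, and hence so is $(\mathcal P-\lambda)\Pi U_n$.

Thus $\lambda\in\sigma(\mathcal P_m)$, and by conjugation $\sigma(\mathcal P_m)=[-1,1]$. By part 1, the closed set $\sigma_{\rm ac}(\mathcal P_m)$ contains $\mathcal G$. It therefore equals $[-1,1]$. ∎
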